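\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\rKO}{\widetilde{KO}}
\newcommand{\rK}{\widetilde{K}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fp}{\mathbb{F}_{p}}

\begin{document}
\title[Fixed point sets of compact Lie groups on disks]{The Fixed Point Sets of a Compact Lie Group Acting Smoothly on a Disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact Lie group with group of components $\pi$, and let $G_{p}\subseteq G$ be the preimage of a Sylow $p$-subgroup of $\pi$. We determine the compact manifolds $F$ that are fixed point sets of smooth actions of $G$ on disks, together with the $G$-vector bundles over $F$ that occur, up to adding a representation, as the restricted tangent bundle of the disk. Apart from the known condition on the homotopy type of $F$, the only requirement is that for each prime $p$ the bundle vanish in reduced $G_{p}$-equivariant $KO$-theory localized at $p$. This extends Oliver's classification from finite groups to all compact Lie groups.

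{\it 2020} MSC: 57S15, 57S25, 19L47, 55S91
\end{abstract}

\maketitle

\section{Introduction}
The problem treated in this paper is to describe, up to diffeomorphism, the fixed point sets of the smooth actions of a given compact Lie group on disks. We fix a non-trivial compact Lie group $G$, with identity component $G_{0}$ and group of components $\pi =G/G_{0}$. For each prime $p$ we write $G_{p}$ for the preimage in $G$ of a Sylow $p$-subgroup of $\pi$, so that $G_{p}=G_{0}$ when $p$ does not divide $|\pi |$. The trivial group counts both as a torus and as a group of prime power order. The letter $F$ denotes a non-empty compact smooth manifold with trivial action. It may have boundary, and its components may have different dimensions. Vector bundles and representations are real unless we say otherwise, and a representation is identified with the product bundle that it defines.

Let $\eta$ be a $G$-vector bundle over $F$ with $\eta ^{G}\cong TF$. We call the pair $(F,\eta )$ \emph{realizable} if there are a smooth action of $G$ on a disk $D$ with $D^{G}=F$ and a representation $V$ with $V^{G}=0$ such that $TD|_{F}\cong \eta \oplus V$. Two conditions will govern realizability. The first concerns only the homotopy type of $F$. We say that $F$ satisfies the \emph{homotopy condition} for $G$ if one of the following holds:
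\begin{enumerate}
\item $G$ is a torus and $F$ is $\Z$-acyclic,
\item $G_{0}$ is a torus, $\pi$ is a non-trivial $p$-group, and $F$ is $\Fp$-acyclic,
\item $G_{0}$ is a torus, $\pi$ is not of prime power order, and $\chi (F)\equiv 1$ modulo the Oliver number $n_{\pi }$ (see Theorem \ref{thm:known}), or
\item $G_{0}$ is non-abelian.
\end{enumerate}
For the second condition, let $\rKO _{H}(F)$ be the cokernel of $RO(H)\rightarrow KO_{H}(F)$, where $H\subseteq G$ is a closed subgroup. Restriction and localization give a homomorphism
$$\rho _{G}:\rKO _{G}(F)\rightarrow \prod _{p}\rKO _{G_{p}}(F)_{(p)},$$
in which $p$ runs over all primes. Our results are the next three theorems.

\begin{theorem}\label{thm:bundle}
Let $\eta$ be a $G$-vector bundle over $F$ with $\eta ^{G}\cong TF$. The pair $(F,\eta )$ is realizable if and only if $F$ satisfies the homotopy condition for $G$ and $\rho _{G}[\eta ]=0$.
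\end{theorem}

\begin{theorem}\label{thm:manifold}
The manifold $F$ is the fixed point set of a smooth action of $G$ on a disk if and only if $F$ satisfies the homotopy condition for $G$ and there is a $\pi$-vector bundle $\xi$ over $F$ with $\xi ^{\pi }\cong TF$ and $\rho _{\pi }[\xi ]=0$.
\end{theorem}

\begin{theorem}\label{thm:pgroup}
Suppose that $G_{0}$ is non-abelian and that $\pi$ is a $p$-group. If $\pi =1$, then $F$ is the fixed point set of a smooth action of $G$ on a disk if and only if $[TF]=0$ in $\rKO (F)$. If $\pi \neq 1$, then $F$ is such a fixed point set if and only if $[TF]$ is the realification of an element of $\rK (F)$ of finite order prime to $p$.
\end{theorem}

The homotopy types of the fixed point sets were found by Jones \cite{jones} and Oliver \cite{o75,o76}. Edmonds and Lee \cite{el} passed from homotopy types to manifolds by thickening a complex along an equivariant vector bundle. Pawa{\l}owski \cite{p89} developed this method for compact Lie groups, realized large classes of parallelizable and stably complex manifolds, and obtained complete answers for certain families of groups; see his survey \cite{p02}. The closest result to ours is due to Oliver \cite{o96}, who proved Theorem \ref{thm:bundle} for finite groups not of prime power order. For such a group $\pi$ he also converted the existence of the bundle $\xi$ into one of six explicit conditions on $[TF]$, according to the structure of $\pi$. Theorem \ref{thm:manifold} shows that the same conditions apply to every compact Lie group with group of components $\pi$, and Theorem \ref{thm:pgroup} covers the groups with non-abelian identity component that his list does not reach. As far as we know, the problem was previously open for general groups of positive dimension. Oliver also treats non-compact fixed point sets in Euclidean spaces, which we do not consider.

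The plan of our construction is that of \cite{op} and \cite{o96}: one maps $F$ to a space whose fixed point sets have no $p$-local homotopy, attaches cells over that space, and thickens. Three steps adapt it to groups of positive dimension. A transfer shows that the conditions imposed by Smith theory hold on the whole of $G_{p}$. This lets us work with complexes on which $G_{0}$ acts trivially, over the fiber of multiplication by a single virtual permutation representation. Finally, when $G_{0}$ is non-abelian, unwanted fixed points are replaced by copies of a disk without fixed points.

\section{Smith theory and the transfer}\label{sec:transfer}
In this section we show that the two conditions are necessary. Choose a point $y_{0}\in F$. We identify $\rKO _{H}(F)$ with the kernel of the restriction $KO_{H}(F)\rightarrow KO_{H}(y_{0})$, so that a bundle $\eta$ determines the class $[\eta ]-[\eta _{y_{0}}]$. If $H$ acts trivially on a finite complex $Y$, then $KO^{*}_{H}(Y)$ is a direct sum of copies of $KO^{*}(Y)$, $K^{*}(Y)$, and $KSp^{*}(Y)$, with one summand for each irreducible representation of $H$ (see \cite{segal}).

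We first record what is known about homotopy types. By a $\pi$-complex we always mean a $\pi$-CW-complex.

\begin{theorem}[Jones \cite{jones}, Oliver \cite{o75,o76}]\label{thm:known}
Let $Y$ be a finite complex.
\begin{enumerate}
\item If $\pi$ is a non-trivial $p$-group, then $Y$ is the fixed point set of a finite contractible $\pi$-complex if and only if $Y$ is $\Fp$-acyclic.
\item If $\pi$ is not of prime power order, then there is an integer $n_{\pi }\geq 0$, depending only on $\pi$, such that $Y$ is the fixed point set of a finite contractible $\pi$-complex if and only if $\chi (Y)\equiv 1 \pmod {n_{\pi }}$.
\item If $G_{0}$ is non-abelian, then $G$ acts smoothly on some disk without fixed points.
\end{enumerate}
\end{theorem}

In part 1 the group may be taken to act through a quotient of order $p$, which is the case treated by Jones. We also need the equivariant transfer.

\begin{theorem}[See \cite{nishida} and {\cite[Chaps. IV and V]{lms}}]\label{thm:transfer}
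Let $S$ be a closed subgroup of a compact Lie group $H$, and let $Y$ be a finite $H$-complex. There is a homomorphism $\tr :KO_{S}(Y)\rightarrow KO_{H}(Y)$ such that $\tr \circ \res$ is multiplication by
$$e(H/S)=\sum _{i}(-1)^{i}[H^{i}(H/S;\R )]\in RO(H).$$
\end{theorem}

The following lemma will be used for both necessity and sufficiency.

\begin{lemma}\label{lem:unit}
Let $P$ be a finite $p$-group, and let $c\in RO(P)$ have an integer valued character and dimension prime to $p$. Then $c$ divides, in $RO(P)$, an integer prime to $p$.
\end{lemma}

\begin{proof} A root of unity of $p$-power order is congruent to $1$ modulo any prime above $p$. Hence $c(g)\equiv c(1)\pmod p$ for every $g\in P$. The element $\prod _{g\in P}(c-c(g))$ of $RO(P)$ has character zero and so is zero. Expanding the product shows that $c$ divides $\prod _{g\in P}c(g)$. \end{proof}

\begin{proposition}\label{prop:nec}
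If $G$ acts smoothly on a disk $D$ with $D^{G}=F$, then $F$ satisfies the homotopy condition for $G$ and $\rho _{G}[TD|_{F}]=0$.
\end{proposition}

\begin{proof} We use two facts of Smith theory (see \cite[Chap. III]{bredon}). The fixed point set of a torus acting smoothly on a compact $\Z$-acyclic manifold is $\Z$-acyclic, and the fixed point set of a finite $p$-group acting smoothly on a compact $\Fp$-acyclic manifold is $\Fp$-acyclic.

These give the homotopy condition when $G_{0}$ is a torus and $\pi$ has prime power order. Suppose that $G_{0}$ is a torus and that $\pi$ is not of prime power order. The join of $D^{G_{0}}$ with a circle, on which $\pi$ acts trivially, is a finite contractible $\pi$-complex. Its fixed point set $F\ast S^{1}$ has Euler characteristic $\chi (F)$, so Theorem \ref{thm:known} gives the required congruence. When $G_{0}$ is non-abelian there is nothing to check.

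Now fix a prime $p$ and put $x=[TD|_{F}]-[T_{y_{0}}D]$. Let $T$ be a maximal torus of $G$, let $N$ be its normalizer in $G_{p}$, and let $S\subseteq N$ be the preimage of a Sylow $p$-subgroup of the finite group $N/T$. The compact manifold $D^{S}=(D^{T})^{S/T}$ is $\Fp$-acyclic, so its reduced integral homology is finite of order prime to $p$. By the Atiyah--Hirzebruch spectral sequence, so are its reduced real, complex, and quaternionic $K$-groups. Thus every element of $\rKO _{S}(D^{S})$ has finite order prime to $p$. The class $\res _{S}(x)$ comes from this group, so it also has finite order prime to $p$.

Since $G_{p}/N=G_{0}/N_{G_{0}}(T)$ has Euler characteristic one, the dimension of $e(G_{p}/S)$ is $[N:S]$, which is prime to $p$. The group $G_{0}$ acts trivially on $H^{*}(G_{p}/S;\R )$, and the action of $G_{p}$ preserves integral cohomology. We may therefore apply Lemma \ref{lem:unit} to $e(G_{p}/S)\in RO(G_{p}/G_{0})$. By Theorem \ref{thm:transfer}, the class $e(G_{p}/S)\cdot \res _{G_{p}}(x)$ has finite order prime to $p$, and the lemma shows that the same holds for $\res _{G_{p}}(x)$. \end{proof}

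\section{A space of obstructions}\label{sec:space}
To prove sufficiency we must extend a class in the kernel of $\rho _{G}$ over a contractible complex. We will do this first for a $\pi$-complex, regarded as a $G$-complex on which $G_{0}$ acts trivially. The present section turns the question into one of extending a map.

\begin{definition}
A pointed $\pi$-space $B$ is \emph{admissible} if $B$ is weakly contractible and if, for every prime $p$ and every non-trivial $p$-subgroup $P\subseteq \pi$, the homotopy groups $\pi _{i}(B^{P},\ast )$ with $i\geq 1$ are abelian and are annihilated by a single integer prime to $p$. A $\pi$-map $Y\rightarrow B$ is \emph{neutral} if, for every such $P$, it takes $Y^{P}$ into the path component of $B^{P}$ that contains the base point.
\end{definition}

\begin{lemma}\label{lem:a}
Let $x\in \rKO _{G}(F)$ satisfy $\rho _{G}(x)=0$. Then there is an element $a\in RO(\pi )$ of dimension one, with integer valued character, such that $ax=0$ and $a^{2}-a\in 2RO(\pi )$.
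\end{lemma}

\begin{proof} For each prime $p$ there is an integer $m_{p}$ prime to $p$ with $m_{p}\res _{G_{p}}(x)=0$. Since $G_{0}$ lies in every $G_{p}$, it follows that $\res _{G_{0}}(x)=0$. The integer $|\pi |$ and the integers $m_{p}[G:G_{p}]$, for $p$ dividing $|\pi |$, have no common prime factor. Hence there are integers $c$ and $c_{p}$ for which
$$a_{1}=c\,[\R [\pi ]]+\sum _{p\,|\,|\pi |}c_{p}m_{p}[\R [G/G_{p}]]$$
has dimension one. For a closed subgroup $H\subseteq G$ of finite index we have $[\R [G/H]]\cdot x=\ind _{H}^{G}\res _{H}(x)$, so $a_{1}x=0$. The ring $RO(\pi )/2$ is finite, and therefore some positive power $a$ of $a_{1}$ is idempotent in it. \end{proof}

\begin{proposition}\label{prop:space}
Let $x\in \rKO _{G}(F)$ satisfy $\rho _{G}(x)=0$. There are an admissible $\pi$-space $B$ and a neutral map $f:F\rightarrow B$ with the following property: if $f$ extends equivariantly over a finite $\pi$-complex $Y\supseteq F$, then $x$ is the restriction of an element of $KO_{G}(Y)$.
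\end{proposition}

\begin{proof} Equivariant real $K$-theory is represented by a ring $G$-spectrum $KO_{G}$, whose restriction to a closed subgroup $H$ represents $KO_{H}$ (see \cite[Chap. XIV]{may}). Take $a$ from Lemma \ref{lem:a}. For $k=1,2$ define a $G$-spectrum $J_{k}$ by the fiber sequence
$$J_{k}\longrightarrow KO_{G}\stackrel{a^{k}}{\longrightarrow }KO_{G},$$
and write $\partial _{k}$ for the connecting homomorphism. There is a map from the first fiber sequence to the second that is the identity on the middle term and multiplication by $a$ on the last term. Put $B=(\Omega ^{\infty }J_{2})^{G_{0}}$. Since $ax=0$, the class $x$ lifts to $J_{1}$. Composing a lift with $J_{1}\rightarrow J_{2}$ gives a $\pi$-map $f:F\rightarrow B$. An extension of $f$ over $Y$, followed by $J_{2}\rightarrow KO_{G}$, is an extension of $x$.

The restriction of $a$ to $G_{0}$ is $1$, so $B$ is weakly contractible. Let $P\subseteq \pi$ be a $p$-subgroup with preimage $H\subseteq G$. Then $\pi _{i}(B^{P})=\pi _{i}^{H}(J_{2})$ lies in a short exact sequence between the cokernel of $a^{2}$ on $KO_{H}^{-i-1}(\mathrm{pt})$ and the kernel of $a^{2}$ on $KO_{H}^{-i}(\mathrm{pt})$. By Lemma \ref{lem:unit}, the restriction of $a^{2}$ to $P$ divides an integer $m$ prime to $p$. Hence $m^{2}$ annihilates all of these homotopy groups, and $B$ is admissible.

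It remains to see that $f$ is neutral. Let $y\in F$. The subgroup $H$ is conjugate to a subgroup of $G_{p}$, and $RO(G_{p})$ is torsion free. So $x$ restricts to zero in $KO_{H}(y)$. The value at $y$ of the chosen lift therefore has the form $\partial _{1}(u)\in \pi _{0}^{H}(J_{1})$, with $u\in KO_{H}^{-1}(\mathrm{pt})$. This last group is a sum of copies of $\Z /2$, so $au=a^{2}u$. The component of $f(y)$ in $B^{P}$ is thus $\partial _{2}(au)=\partial _{2}(a^{2}u)=0$. \end{proof}

\section{Removing the obstructions}\label{sec:cells}
We now attach cells to $F$, one subgroup at a time. The homological part of the argument follows \cite{o75}. The obstruction to extending a map to $B$ over a cell fixed by a $p$-subgroup has order prime to $p$. It can therefore be removed by taking a multiple of the attaching map, which does no harm to homology modulo $p$.

\begin{definition}
A non-empty finite $\pi$-complex $Y$ is \emph{Smith acyclic} if $Y^{P}$ is $\Fp$-acyclic for every prime $p$ and every non-trivial $p$-subgroup $P\subseteq \pi$.
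\end{definition}

\begin{lemma}[See \cite{o75}]\label{lem:proj}
Let $W$ be a finite group, and let $Y$ be a non-empty finite $W$-complex such that $Y^{Q}$ is $\Fp$-acyclic for every non-trivial $p$-subgroup $Q\subseteq W$. Suppose that $M=\widetilde{H}_{*}(Y;\Fp )$ is concentrated in one degree. Then $M$ is a projective $\Fp W$-module. If in addition $\chi (Y^{g})=1$ for every $g\neq 1$ of order prime to $p$, then $M$ is free.
\end{lemma}

\begin{proof} Let $S$ be a Sylow $p$-subgroup of $W$. For projectivity we may assume that $S\neq 1$. By the Mayer--Vietoris sequence, the union $Y'$ of the sets $Y^{Q}$ with $1\neq Q\subseteq S$ is $\Fp$-acyclic. Hence $M$ is the only homology group of $C_{*}(Y,Y';\Fp )$, which is a bounded complex of free $\Fp S$-modules. Free $\Fp S$-modules are also injective, so this complex splits from both ends. Thus $M$ is projective over $\Fp S$, and therefore over $\Fp W$.

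Computing on cellular chains, we find that the Brauer character of $M$ at $g$ is $\pm (\chi (Y^{g})-1)$. Under the additional hypothesis it is a rational multiple of the regular character. The Brauer characters of the indecomposable projective modules are linearly independent, and the projective cover of the trivial module occurs exactly once in $\Fp W$. The multiple is therefore an integer, and $M$ is free. \end{proof}

\begin{lemma}\label{lem:smith}
Let $B$ be admissible, let $A$ be a finite $\pi$-complex with $A^{\pi }\neq \emptyset$, and let $f:A\rightarrow B$ be neutral. Then $f$ extends over a Smith acyclic complex $Y\supseteq A$. If $A^{\pi }$ is the fixed point set of some finite contractible $\pi$-complex, then we can arrange that $Y^{\pi }=A^{\pi }$.
\end{lemma}

\begin{proof} Let $C$ be a point in the general case, and a finite contractible $\pi$-complex with $C^{\pi }=A^{\pi }$ in the special case. We begin with $Y=A$ and enlarge $Y$ repeatedly, extending $f$ as we go. Every cell that we attach has positive dimension, so the extended map remains neutral.

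For each subgroup $H\subseteq \pi$ that is not of prime power order, wedge copies of $(\pi /H)_{+}\wedge S^{1}$ or $(\pi /H)_{+}\wedge S^{2}$ onto $Y$ at a fixed point, until the alternating count of the cells of type $\pi /H$ is the same in $Y$ as in $C$. Extend $f$ over these by a constant map. In the special case no such cells are needed for $H=\pi$. We now have
\begin{equation}\label{eq:euler}
\chi (Y^{H})=\chi (C^{H})\quad \text{for every $H$ not of prime power order.}
\end{equation}
All later cells will have isotropy groups of prime power order, so \eqref{eq:euler} will continue to hold.

Next we treat the conjugacy classes of non-trivial subgroups of prime power order, larger subgroups first. Let $P$ be a $p$-subgroup, and suppose that all larger ones have been treated. In the special case, if $P=\pi$, then $Y^{P}=C^{P}$ is already $\Fp$-acyclic and we do nothing. Otherwise put $W=N_{\pi }(P)/P$, and let $m$ be an integer prime to $p$ that annihilates the groups $\pi _{i}(B^{P},\ast )$ for $i\geq 1$. We may attach a cell $\pi /P\times D^{i+1}$ along any map $S^{i}\rightarrow Y^{P}$ that becomes null-homotopic in $B^{P}$. Doing so adds a free $W$-orbit of cells to $Y^{P}$, and it does not change the fixed point sets already treated.

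Since $f$ is neutral, we can attach $1$-cells to make $Y^{P}$ connected. The image of $\pi _{1}(Y^{P})$ in $\pi _{1}(B^{P})$ is finitely generated, abelian, and annihilated by $m$. It is therefore finite, and the kernel is finitely generated. Kill the kernel with $2$-cells. Now $\pi _{1}(Y^{P})$ is finite of order prime to $p$, and so all homotopy groups of $Y^{P}$ are finitely generated. Choose $n\geq \max (2,\dim Y^{P})$. For $i=2,\ldots ,n-1$ in turn, attach $(i+1)$-cells along $m$ times each member of a finite generating set of $\pi _{i}(Y^{P})$. After this, $\dim Y^{P}\leq n$, and $\pi _{i}(Y^{P})$ is finite of order prime to $p$ for all $i<n$.

Apply the Hurewicz theorem, modulo finite groups of order prime to $p$, to the universal cover of $Y^{P}$. The reduced $\Fp$-homology of this cover is concentrated in degree $n$, and each class in it is represented by a map from $S^{n}$. The covering has degree prime to $p$, so it is surjective on $\Fp$-homology. Both statements therefore hold for $Y^{P}$ as well.

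Let $g\neq 1$ be an element of $W$ of order prime to $p$, and let $H\subseteq \pi$ be the preimage of $\langle g\rangle$. Then $H$ is not of prime power order. Since $C^{P}$ is $\Fp$-acyclic, the Brauer character computation in Lemma \ref{lem:proj} gives $\chi (C^{H})=1$. By \eqref{eq:euler} we get $\chi ((Y^{P})^{g})=1$. The non-trivial $p$-subgroups of $W$ have $\Fp$-acyclic fixed point sets in $Y^{P}$, because their preimages have already been treated. Lemma \ref{lem:proj} now shows that $H_{n}(Y^{P};\Fp )$ is a free $\Fp W$-module.

Represent a basis of this module by elements of $\pi _{n}(Y^{P})$, and attach cells $\pi /P\times D^{n+1}$ along $m$ times these elements. The multiples are null-homotopic in $B^{P}$ and still form a basis, so $Y^{P}$ becomes $\Fp$-acyclic. This completes the induction. In the special case we have attached no cell with isotropy group $\pi$. \end{proof}

What remains is a finiteness obstruction. Let $Y$ be Smith acyclic. By attaching finitely many free cells we obtain, for some $n\geq 2$, an $(n-1)$-connected complex $Y'$ of dimension at most $n$. The module $H_{n}(Y')$ is free over $\Z$, and by Lemma \ref{lem:proj} it is projective modulo every prime. It is therefore a projective $\Z \pi$-module (see \cite[Section VI.8]{brown}). It follows that the reduced chain complex of $Y$ is quasi-isomorphic to a bounded complex of finitely generated projective modules. Let
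$$\gamma (Y)\in \rK _{0}(\Z \pi )$$
be the alternating sum of these modules. Wedges, reduced suspensions, and quotients by Smith acyclic subcomplexes preserve Smith acyclicity, and we have
$$\gamma (Y_{1}\vee Y_{2})=\gamma (Y_{1})+\gamma (Y_{2}),\qquad \gamma (\Sigma Y)=-\gamma (Y),$$
$$\gamma (Y_{2}/Y_{1})=\gamma (Y_{2})-\gamma (Y_{1}).$$
If $\gamma (Y)=0$, then $H_{n}(Y')$ is stably free. In that case finitely many further free cells, of dimensions $n$ and $n+1$, make $Y'$ contractible.

\begin{proposition}\label{prop:extend}
Let $x\in \rKO _{G}(F)$ satisfy $\rho _{G}(x)=0$. There is a finite contractible $\pi$-complex $Y$, containing $F$ as a subcomplex of $Y^{\pi }$, such that $x$ extends to $KO_{G}(Y)$. If $\pi \neq 1$ and $F$ is the fixed point set of some finite contractible $\pi$-complex, then we can arrange that $Y^{\pi }=F$.
\end{proposition}

\begin{proof} Take $f:F\rightarrow B$ from Proposition \ref{prop:space}, and use Lemma \ref{lem:smith} to extend it over a Smith acyclic complex $Y_{1}$. Suppose that $R$ is a pointed Smith acyclic complex with $\gamma (R)=-\gamma (Y_{1})$. Extend $f$ over $Y_{1}\vee R$ by a constant map on $R$, and attach free cells to obtain a finite contractible complex $Y$. The map extends over these cells because $B$ is weakly contractible. Hence $x$ extends over $Y$. For the first statement we may simply take $R=\Sigma Y_{1}$.

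For the second statement, let $C$ be a finite contractible $\pi$-complex with $C^{\pi }=F$. Then $C$ is Smith acyclic and $\gamma (C)=0$. Choose $Y_{1}$ with $Y_{1}^{\pi }=F$. Apply Lemma \ref{lem:smith} once more, with a point in place of $B$, to embed $Y_{1}\cup _{F}C$ in a Smith acyclic complex $Y_{2}$ with $Y_{2}^{\pi }=F$. The complex
$$R=(Y_{2}/Y_{1})\vee \Sigma (Y_{2}/C)$$
has a single fixed point, and $\gamma (R)=-\gamma (Y_{1})$. Since $\pi \neq 1$, free cells add no fixed points, and so $Y^{\pi }=F$. \end{proof}

\section{Equivariant thickening}\label{sec:thick}
In this section we pass from complexes to disks.

\begin{definition}
A \emph{finite complex on $F$} is a $G$-space $X$ obtained from $F$ by successively attaching finitely many cells $G/H\times D^{k}$, where each $H$ is a proper closed subgroup of $G$. In particular $X^{G}=F$.
\end{definition}

For each proper closed subgroup $H\subset G$ we choose an orthogonal representation $U_{H}$ with a unit vector $u_{H}$ whose isotropy group is $H$ (see \cite[Chap. 0]{bredon}). After discarding the trivial summand we may assume that $U_{H}^{G}=0$. The line through $u_{H}$ and the tangent space to its orbit show that the restriction of $U_{H}$ to $H$ contains $\R \oplus \mathfrak{g}/\mathfrak{h}$.

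\begin{lemma}\label{lem:bundle}
Let $X$ be a finite complex on $F$, and let $\eta$ be a $G$-vector bundle over $F$ whose class extends to $KO_{G}(X)$. Then there is a $G$-vector bundle $E$ over $X$ such that $E|_{F}\cong \eta \oplus V$ for some representation $V$ with $V^{G}=0$.
\end{lemma}

\begin{proof} Every $G$-vector bundle over a compact space is a summand of a product bundle \cite{segal}. Hence there is a bundle $E'$ over $X$ with $E'|_{F}\cong \eta \oplus V\oplus \R ^{j}$, where $V^{G}=0$ and $G$ acts trivially on $\R ^{j}$. For each cell $G/H\times D^{k}$ outside $F$, add $j+k$ copies of $U_{H}$ to both $E'$ and $V$. Over that cell, the space of $j$-frames in the $H$-fixed part of a fiber is then $(k-1)$-connected. The $j$ invariant independent sections over $F$ therefore extend over $X$, one cell at a time. Let $E$ be the quotient of $E'$ by their span. \end{proof}

The next result is a form of the thickening theorem of Edmonds and Lee \cite{el} and Pawa{\l}owski \cite{p89}. We include a proof of the version that we need.

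\begin{proposition}[See \cite{el,p89}]\label{prop:thick}
Let $X$ be a contractible finite complex on $F$, and let $E$ be a $G$-vector bundle over $X$ with $(E|_{F})^{G}\cong TF$. Then $(F,E|_{F})$ is realizable.
\end{proposition}

\begin{proof} For each stage $X'$ in the construction of $X$ we will produce the following data:
\begin{itemize}
\item a compact smooth $G$-manifold $M$ with $M^{G}=F$,
\item a $G$-homotopy equivalence $h:M\rightarrow X'$ that is the identity on $F$, and
\item an isomorphism $\theta :TM\cong h^{*}E\oplus V$, where $V^{G}=0$.
\end{itemize}
For $X'=F$, write $E|_{F}=TF\oplus \nu$ and let $M$ be the disk bundle of $\nu$. At any stage we may replace $M$ by $M\times D(U)$ and $V$ by $V\oplus U$, provided that $U^{G}=0$. All corners that arise are disjoint from $F$, and we round them equivariantly.

Suppose that $X''$ is obtained from $X'$ by attaching $G/H\times D^{k}$. Choose a smooth map $\alpha :S^{k-1}\rightarrow (\mathrm{int}\,M)^{H}$ such that $h\alpha$ is homotopic in $(X')^{H}$ to the attaching map. The homotopy and the cell together extend $h$ to a $G$-homotopy equivalence
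$$M\cup _{\alpha }(G/H\times D^{k})\rightarrow X''.$$
The pullback of $E$ to $D^{k}$ is a product $H$-bundle, with fiber $E_{0}$ say. Thus $\theta$ gives an $H$-trivialization
\begin{equation}\label{eq:triv}
\alpha ^{*}TM\cong S^{k-1}\times (E_{0}\oplus V).
\end{equation}

Take $U=U_{H}\otimes \R ^{l}$ with $l$ large. The formula
$$(gH,s)\mapsto \Bigl( g\alpha (s),\ gu_{H}\otimes \tfrac{1}{\sqrt{2}}(1,s,0,\ldots ,0)\Bigr)$$
embeds $G/H\times S^{k-1}$ equivariantly in the boundary of $M\times D(U)$. We replace $M$, $V$, and $\alpha$ accordingly, so that \eqref{eq:triv} still holds. Let $\mu$ be the normal bundle of this embedding in $\partial M$, restricted to $S^{k-1}$. The tangent bundle of the sphere, the normal line to the boundary, and the directions along the orbits give
$$\alpha ^{*}TM=L\oplus \mu ,\qquad \text{where }L=\R ^{k}\oplus \mathfrak{g}/\mathfrak{h}.$$

By \eqref{eq:triv} we obtain a map from $S^{k-1}$ to the space of $H$-monomorphisms $L\rightarrow E_{0}\oplus V$. This space is a product of real, complex, and quaternionic Stiefel manifolds. Every irreducible summand of $L$ occurs in $U_{H}$, so the space is $(k-1)$-connected when $l$ is large enough. Hence \eqref{eq:triv} is homotopic to the sum of a constant embedding of $L$ and a trivialization $\mu \cong S^{k-1}\times L'$, where $L\oplus L'\cong E_{0}\oplus V$.

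Use this trivialization of $\mu$ to attach the handle $G\times _{H}(D^{k}\times D(L'))$ to $M$. The handle has no $G$-fixed points, and the new manifold deformation retracts equivariantly onto $M\cup _{\alpha }(G/H\times D^{k})$. Its tangent bundle along $D^{k}$ is the product bundle $L\oplus L'$. By the choice of trivialization, $\theta$ extends over the handle. This completes the induction.

At the last stage $M$ is contractible. Choose $U$ with $U^{G}=0$ and $\dim U\geq 6$. The boundary of $M\times D(U)$ is homotopy equivalent to the join $\partial M\ast S(U)$ and is therefore simply connected. By the $h$-cobordism theorem \cite{milnor}, $M\times D(U)$ is diffeomorphic to a disk. \end{proof}

\section{Fixed point sets}
We can now assemble the proofs of the theorems stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:bundle}] Adding a representation does not change a class in $\rKO _{G}(F)$, so necessity follows from Proposition \ref{prop:nec}. Conversely, suppose that both conditions hold, and put $x=[\eta ]-[\eta _{y_{0}}]$. By Lemma \ref{lem:bundle} and Proposition \ref{prop:thick}, it is enough to find a contractible finite complex $X$ on $F$ such that $x$ extends to $KO_{G}(X)$.

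\medskip\noindent
Case I: $G$ is a torus. Here $F$ is $\Z$-acyclic, so $x=0$. Let $G$ act on a circle through a non-trivial character, and let $X$ be the join of $F$ with this circle. The underlying space of $X$ is the double suspension of $F$, which is contractible.

\medskip\noindent
Case II: $G_{0}$ is a torus and $\pi \neq 1$. By the homotopy condition and Theorem \ref{thm:known}, $F$ is the fixed point set of a finite contractible $\pi$-complex. Let $X$ be the complex $Y$ given by the second statement of Proposition \ref{prop:extend}.

\medskip\noindent
Case III: $G_{0}$ is non-abelian. Let $Y$ be given by the first statement of Proposition \ref{prop:extend}. Its fixed point set may be larger than $F$. By Theorem \ref{thm:known}, there is a disk $Z$ on which $G$ acts smoothly without fixed points. Form the pushout
$$X=F\cup _{F\times Z}(Y\times Z)$$
along the projection $F\times Z\rightarrow F$. Since $Z$ is contractible, the natural $G$-map $X\rightarrow Y$ is a homotopy equivalence of underlying spaces. It is also the identity on $F$. Hence $X$ is contractible and $x$ extends over $X$.

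Each cell $\pi /H\times D^{k}$ of $Y$ outside $F$ contributes $(\pi /H\times Z)\times D^{k}$ to $X$. The compact smooth $G$-manifold $\pi /H\times Z$ is a finite $G$-complex \cite{illman}, and it has no fixed points. Therefore $X$ is a finite complex on $F$. \end{proof}

\begin{proof}[Proof of Theorem \ref{thm:manifold}] Suppose that $F=D^{G}$, and put $\eta =TD|_{F}$. Taking $G_{0}$-fixed vectors gives homomorphisms $\rKO _{G_{p}}(F)\rightarrow \rKO _{G_{p}/G_{0}}(F)$. By Proposition \ref{prop:nec}, the homotopy condition holds and the $\pi$-bundle $\xi =\eta ^{G_{0}}$ satisfies $\rho _{\pi }[\xi ]=0$. Also $\xi ^{\pi }=TF$.

Conversely, a bundle $\xi$ as in the statement may be regarded as a $G$-vector bundle. It then satisfies $\rho _{G}[\xi ]=0$, and Theorem \ref{thm:bundle} applies. \end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pgroup}] The homotopy condition holds because $G_{0}$ is non-abelian. If $\pi =1$, then $\rho _{\pi }$ is injective and the result follows from Theorem \ref{thm:manifold}. So assume that $\pi \neq 1$. For a $\pi$-bundle $\xi$, the equation $\rho _{\pi }[\xi ]=0$ says exactly that $[\xi ]\in \rKO _{\pi }(F)$ has finite order prime to $p$ and maps to zero in $\rKO (F)$. Write $r$ for realification and $c$ for complexification.

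Suppose that such a bundle $\xi$ exists with $\xi ^{\pi }\cong TF$. The class of each multiplicity bundle in the isotypic decomposition of $\xi$ has finite order prime to $p$. If $p=2$, then $[TF]$ has odd order $m$. Since $rc=2$, we get $[TF]=r\bigl(\frac{m+1}{2}c[TF]\bigr)$, as required. If $p$ is odd, then every non-trivial irreducible representation of $\pi$ is of complex type. Thus $\xi =TF\oplus \nu$, where $\nu$ is a complex bundle whose class in $\rK (F)$ has finite order prime to $p$. Hence $[TF]=r(-[\nu ])$.

Conversely, suppose that $[TF]=r(z)$, where $z$ has finite order prime to $p$. Let $\zeta$ be a complex bundle representing $-z$, and let $\lambda$ be a non-trivial one-dimensional complex representation of $\pi$. The bundle $\xi =TF\oplus (\zeta \otimes _{\mathbb{C}}\lambda )$ satisfies $\xi ^{\pi }=TF$ and $\rho _{\pi }[\xi ]=0$, so Theorem \ref{thm:manifold} applies. \end{proof}

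For example, the non-empty fixed point sets of $O(3)$ on disks are exactly the compact manifolds $F$ for which $[TF]$ has odd order in $\rKO (F)$. The lens space $S^{5}/(\Z /5)$, for the action by scalars, is one of them. It is not a fixed point set of $SO(3)$ on a disk, because its first Pontryagin class is three times a generator of $H^{4}\cong \Z /5$.

Theorem \ref{thm:bundle} also describes the representations at isolated fixed points.

\begin{corollary}
Suppose that $G_{0}$ is non-abelian, and let $V_{1},\ldots ,V_{k}$ be representations with $V_{i}^{G}=0$. The following are equivalent:
\begin{enumerate}
\item for some representation $V$, there is a smooth action of $G$ on a disk with exactly $k$ fixed points, at which the tangential representations are $V_{1}\oplus V,\ldots ,V_{k}\oplus V$;
\item the characters of $V_{1},\ldots ,V_{k}$ agree on every component of $G$ whose order in $\pi$ is one or a prime power.
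\end{enumerate}
\end{corollary}

\begin{proof} Let $F$ consist of $k$ points, and let $\eta$ have fibers $V_{1},\ldots ,V_{k}$. Each group $RO(G_{p})$ is torsion free, so $\rho _{G}[\eta ]=0$ if and only if the $V_{i}$ become isomorphic on every $G_{p}$. The union of the conjugates of the subgroups $G_{p}$ is the union of the components named in statement 2. The result now follows from Theorem \ref{thm:bundle}. \end{proof}

\end{document}
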